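\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citingtheorem}{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\smc}{\mathrm{smc}}
\newcommand{\bsc}{\mathrm{bsc}}
\newcommand{\shc}{\mathrm{sc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\voct}{V_{\mathrm{oct}}}

\title[Stable map complexity and volume]{Stable map complexity of 3-manifolds is almost linear in the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stable map complexity of a link in a compact orientable 3-manifold, or equivalently its branched shadow complexity, is $O(V\log^3(V+2))$, where $V$ is the hyperbolic volume of the exterior. This replaces a quadratic upper bound, and matches the known lower bound up to the logarithmic factor. The proof also shows that a closed orientable 3-manifold with $n$ tetrahedra bounds a 4-manifold with $O(n\log^3 n)$ simplices. Finally, we show that the stable map complexity is at most seven times the shadow complexity, and that the two can differ.
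\end{abstract}

\maketitle

\section*{Introduction}

The singular fibers of a generic map from a 3-manifold to the plane reflect the geometry of the manifold. By Levine \cite{Lev65}, every closed orientable 3-manifold has a stable map into $\R^2$ without cusp points. A component of a fiber of such a map contains at most two singular points, and the components containing two are of two types, called $\mathrm{II}^2$ and $\mathrm{II}^3$. Saeki \cite{Sae96} proved that they can be avoided exactly when the manifold is a graph manifold. Costantino--Thurston \cite{CT08} and Gromov \cite{Gro09} bounded their number from below by a multiple of the Gromov norm.

Turaev's shadows \cite{Tur94} give a combinatorial counterpart of these maps. Let $M$ be a compact orientable 3-manifold whose boundary is a possibly empty union of tori, and let $L\subset M$ be a possibly empty link. The least number of vertices of a shadow of $(M,L)$ is denoted by $\shc(M,L)$, and that of a branched shadow by $\bsc(M,L)$. Ishikawa--Koda \cite{IK17} defined the \emph{stable map complexity} $\smc(M,L)$ as the least value of $|\mathrm{II}^2(f)|+2|\mathrm{II}^3(f)|$ over maps $f$ of $(M,L)$ to the plane. Their main theorem is the equality
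\[
\smc(M,L)=\bsc(M,L).
\]
Stable maps of particular hyperbolic links have since been studied in \cite{FK21,IcK24}.

The equality does not say how large the common value is. Write $\vol(M)$ for the total volume of the hyperbolic pieces of $M$. Costantino--Thurston \cite{CT08} proved that $\shc(M)$ lies between a multiple of $\vol(M)$ and a multiple of $\vol(M)^2$, and they gave a quadratic bound for stable maps of hyperbolic manifolds as well. To our knowledge these upper bounds have not been improved. Our main result closes the gap up to a logarithmic factor. Here $E(L)$ is the exterior of $L$, and $\voct$ is the volume of the regular ideal octahedron.

\begin{citingtheorem}[Theorem \ref{thm:volume}]
There is a universal constant $C$ such that, for every $(M,L)$ as above and $V=\vol(E(L))$,
\[
\frac{V}{2\voct}\leqslant \smc(M,L)=\bsc(M,L)\leqslant C\,V\log^3(V+2).
\]
\end{citingtheorem}

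The new part is the upper bound. It is closely related to the problem of filling a 3-manifold efficiently by a 4-manifold. Gromov \cite{Gro96,Gro99} conjectured that null-cobordant manifolds have fillings of linear size. For a 3-manifold with $n$ tetrahedra, Costantino--Thurston obtained a filling with $O(n^2)$ simplices. Manin--Weinberger \cite{MW23}, building on \cite{CDMW18}, lowered this to $O(n^{1+\varepsilon})$ for every $\varepsilon>0$. See Lim \cite{Lim26} for a recent account. We obtain a polylogarithmic bound.

\begin{citingtheorem}[Theorem \ref{thm:triangulated}]
There is a universal constant $C$ with the following property. Let $M$ be a closed orientable $3$-manifold triangulated with $n\geqslant2$ tetrahedra, and let $L$ be a link in the $1$-skeleton. Then $\smc(M,L)\leqslant Cn\log^3n$. Moreover, $M$ bounds an oriented $4$-manifold triangulated with at most $Cn\log^3n$ simplices, at most $C$ of which meet at any vertex.
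\end{citingtheorem}

The quadratic bound comes from projecting $M$ to the plane, where the edges cross quadratically often. We instead give each vertex a random binary address and map $M$ to a product of four binary trees. This construction is a randomized variant of Berdnikov's \emph{parsimonious cones} \cite{Ber22}, which are homotopy cones of bounded degree assembled from binary trees. The plan of placing a manifold in a larger space at random and filling it there comes from \cite{GG12,CDMW18}.

A cone only supplies a 4-chain bounded by $M$, and that chain has large coefficients. We show that the coefficients cancel well enough to be spread over a fifth tree, where they become bounded. We then turn a bounded chain into a branched shadow by canceling the triple points of an immersed surface in pairs.

Ishikawa--Koda \cite[Remark~1.2]{IK17} also asked whether $\shc=\bsc$, that is, whether the branching can be dropped from their theorem. It cannot, but dropping it costs only a constant factor.

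\begin{citingtheorem}[Theorem \ref{thm:branching}]
We always have $\shc(M,L)\leqslant\smc(M,L)\leqslant7\,\shc(M,L)$. There is a hyperbolic $3$-manifold $X$ with $\shc(X)=1$ and $\smc(X)\geqslant2$.
\end{citingtheorem}

The statement one would most like to have is $\smc(M)\leqslant C\,\vol(M)$. We have neither proved nor disproved it. The factor $\log^3$ is the best we can obtain, and we know of no superlinear lower bound.

\vspace{1em}

Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:pieces} bounds the complexity of a manifold made of small pieces. In Section \ref{sec:chains} we pass from cubical chains to stable maps, and in Section \ref{sec:trees} we construct the chains. The first two theorems are proved in Section \ref{sec:volume} and the third in Section \ref{sec:branching}.

Our constructions are piecewise linear, and logarithms are to the base 2. In a proof, \emph{bounded} means bounded in terms of the constant $D$ in the statement, or universally if there is none.

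\section{Preliminaries}\label{sec:prelim}

Unless we say otherwise, a 3-manifold is compact, connected and oriented, and its boundary is a possibly empty union of tori. A \emph{Dehn filling} may leave some or all of the boundary tori unfilled.

\subsection{Shadows and stable maps}

We use the definitions of \cite[Section~1]{IK17}. A \emph{shadow} of $(M,L)$ is a simple polyhedron $P$, properly and locally flatly embedded in an oriented 4-manifold $W$ that collapses onto it. The components of $\partial P$ are colored $i$, $e$ or $f$. The link $L$ is the part colored $i$, and $M$ is $\partial W$ minus an open neighborhood of the part colored $e$. A \emph{branching} is an orientation of the regions such that the three orientations induced on a singular edge never all agree.

Boundary vertices can be traded one for one for true vertices, keeping a branching if there is one \cite[proof of Theorem~2.2]{IK17}. We therefore consider only shadows without boundary vertices.

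The maps in the definition of $\smc(M,L)$ are stable and without cusp points in $\Int M$, submersive on $\partial M$, and have definite folds along $L$. We need only the following facts about them.

\begin{theorem}[{\cite[Theorem~2.2, Corollaries~2.6, 2.8, 2.10, Proposition~2.11]{IK17}}]\label{thm:IK}
\hfill
\begin{enumerate}
\item $\bsc(M,L)=\smc(M,L)=\smc(E(L))$.
\item $\smc$ is subadditive under connected sum and under gluing along boundary tori. It does not increase when two boundary tori of one manifold are glued together.
\item $\smc(M)=0$ if and only if $M$ is a graph manifold.
\end{enumerate}
\end{theorem}

In particular, Dehn filling does not increase $\smc$.

\subsection{Hyperbolic pieces}

A \emph{block} is $S^3$ minus open balls around the four vertices of the standard tetrahedral graph, together with the six remaining arcs of the graph.

Let $Q$ be a regular neighborhood, in a simple polyhedron, of a component of the singular set having $q\geqslant1$ vertices. Take a block for each vertex. For each edge, glue two boundary spheres by an orientation-reversing map that joins the arcs as the sheets of $Q$ are joined. This gives a link in $\#_{q+1}S^1\times S^2$, with one component for each circle of $\partial Q$. Let $X_Q$ be its exterior.

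\begin{theorem}[{\cite[Section~3]{CT08}}]\label{thm:CT}
The manifold $X_Q$ has $Q$ as a shadow, and is hyperbolic of volume $2q\voct$. A $3$-manifold $M$ with a shadow $P$ is a union, along tori, of graph manifolds and of the manifolds $X_Q$ given by the singular components of $P$ that contain vertices. Moreover $\vol(M)\leqslant2\voct\,\shc(M)$.
\end{theorem}

The next result is due to J{\o}rgensen and Thurston. A full proof is in \cite{KR11}.

\begin{theorem}\label{thm:JT}
There is a constant $C$ such that every finite-volume hyperbolic $3$-manifold $M$ is a Dehn filling of a $3$-manifold triangulated with at most $C\,\vol(M)$ tetrahedra.
\end{theorem}

\section{Manifolds made of bounded pieces}\label{sec:pieces}

Let $\Sigma$ be a compact connected oriented surface with non-empty boundary, and put $N_\Sigma=\partial(\Sigma\times D^2)$. Fix an arc $I\subset\partial D^2$. A generic link in $\Int\Sigma\times I\subset N_\Sigma$ has a diagram on $\Sigma$. The following lemma is the construction of \cite[Section~3]{IK17}, with $\Sigma$ in place of a disk.

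\begin{lemma}\label{lem:diagram}
If a link $\Lambda\subset N_\Sigma$ has a diagram on $\Sigma$ with $k$ crossings, then $\smc(E(\Lambda))\leqslant k$.
\end{lemma}

\begin{proof}
Join each point of $\Lambda$ to $\Sigma\times\{0\}$ along a radius of $D^2$. The resulting annuli, together with $\Sigma\times\{0\}$, form a shadow of $(N_\Sigma,\Lambda)$, in which $\Lambda$ is colored $i$ and $\partial\Sigma$ is colored $f$. Its vertices are the $k$ crossings. Orient the regions in $\Sigma$ as $\Sigma$ is oriented, and the annuli arbitrarily. The two sheets of $\Sigma$ along a singular edge induce opposite orientations on it, so this is a branching. Now apply Theorem \ref{thm:IK}~(1).
\end{proof}

\begin{lemma}\label{lem:pieces}
For each $D$ there is a constant $C$ with the following property. Let $X$ be a triangulated $3$-manifold. Let $F\subset X$ be a subcomplex which is a properly embedded two-sided surface, all of whose boundary circles are essential in $\partial X$. If $F$ cuts $X$ into $m$ pieces, each having at most $D$ tetrahedra, then $\smc(X)\leqslant Cm$.
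\end{lemma}

\begin{proof}
Order the vertices of $X$. This identifies each component of $F$ with one of finitely many oriented model surfaces. Each oriented piece, together with the identifications of its copies of components of $F$ with the models, is then of one of finitely many \emph{types}. Every choice below is made once for each model or type, so the number of types stays finite.

First drill out of $X$, for each component of $F$, a system of curves on that component cutting it into a connected planar surface. Then fill all boundary tori. A torus that meets $F$ is filled along the slope of $\partial F$, and any other torus along a slope chosen for the type of its piece. We obtain a closed manifold and a link $\Lambda$, consisting of the cores, such that $X$ is a Dehn filling of $E(\Lambda)$. Meridian disks cap off the planar surfaces to spheres transverse to $\Lambda$. Each piece has gained some 2-handles and solid tori, and is now a closed manifold minus open balls.

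By the Lickorish--Wallace theorem, surgery on a link in the interior of a piece, disjoint from $\Lambda$, turns the piece into $S^3$ minus open balls. Perform these surgeries and add the dual links to $\Lambda$. Then $X$ is still a Dehn filling of $E(\Lambda)$.

Let $\Sigma$ be an oriented surface made of one disk for each piece and one band for each sphere. Consider the projection $N_\Sigma\to\Sigma$. The preimage of the cocore $b$ of a band is a sphere. The preimage $N_\Delta$ of a disk $\Delta$, enlarged by its half-bands, is $S^3$ minus open balls. For each model sphere, fix an identification with the preimage of $b$ that puts the points of $\Lambda$ in $\Int b\times I$, with distinct projections to $b$. An orientation-preserving homeomorphism of $S^2$ is isotopic to the identity. Hence these identifications extend, for each type, to a homeomorphism from the piece to $N_\Delta$.

The complement of $\Int\Delta\times I$ in $N_\Delta$ is a neighborhood of a tree with one endpoint on each boundary sphere. By general position we can push the part of $\Lambda$ in $N_\Delta$ into $\Delta\times I$, fixing its endpoints. So each type has a tangle diagram on its disk. Together these form a diagram of $\Lambda$ on $\Sigma$ with at most $Cm$ crossings, and Lemma \ref{lem:diagram} applies.
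\end{proof}

Let $G$ be a finite connected graph with a closed 3-manifold at each vertex. For each edge $e$, remove a ball from the manifolds at its ends and glue the two boundary spheres, reversing orientation. We call the result the \emph{connected sum along $G$}, and write $S_e$ for the sphere corresponding to $e$.

\begin{lemma}\label{lem:cancel}
Let $N$ be a connected sum along $G$, where one vertex carries $M$ and all the others carry $S^3$. Let $L\subset M$ be a link missing the removed balls. Let $e_1,\dots,e_r$ be the edges outside a spanning tree of $G$. Suppose that $K_1,\dots,K_r$ are disjoint knots in $N\setminus L$ such that $K_i$ meets $S_{e_i}$ transversely once and misses $S_{e_j}$ for $j>i$. Then integral surgery on $K_1\cup\dots\cup K_r$ turns $(N,L)$ into $(M,L)$.
\end{lemma}

\begin{proof}
A regular neighborhood of $K_r\cup S_{e_r}$ is a punctured $S^1\times S^2$ missing $L$ and the other knots. Integral surgery on $K_r$ turns it into a ball. Replacing this neighborhood by a ball also gives the connected sum along $G\setminus e_r$. In that manifold the other knots meet the remaining spheres as before, so we may use induction on $r$. For $r=0$ the connected sum is $M$.
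\end{proof}

\section{Cubical chains and stable maps}\label{sec:chains}

Let $Z$ be a finite connected subcomplex of a product of five trees of valence at most 3, with the product decomposition into cubes. Write $|Z|$ for its number of vertices. We call $Z$ \emph{admissible} if its 1-skeleton has a spanning tree with the following property: the remaining edges can be ordered so that each is a side of a square of $Z$ whose other three sides lie in the tree or come earlier.

\begin{definition}
Let $L$ be a link in a closed 3-manifold $M$. A \emph{$D$-filling} of $(M,L)$ consists of
\begin{itemize}
\item an admissible complex $Z$;
\item a decomposition of $M$ into cubes, with $L$ in its 1-skeleton;
\item a map $f:M\to Z$ sending each cube isometrically onto a cube, with at most $D$ 3-cubes of $M$ over any 3-cube of $Z$; and
\item an integral cellular 4-chain $\gamma$ in $Z$ such that $\partial\gamma=f_*[M]$ and all coefficients of $\gamma$ have absolute value at most $D$.
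\end{itemize}
\end{definition}

\begin{proposition}\label{prop:chain}
For each $D$ there is a constant $C$ such that, if $(M,L)$ has a $D$-filling in $Z$, then the following hold.
\begin{enumerate}
\item $\smc(M,L)\leqslant C|Z|$.
\item $M$ bounds an oriented $4$-manifold triangulated with at most $C|Z|$ simplices, at most $C$ of which meet at any vertex.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N_0$ be the disjoint union of $M$ and of $|\gamma(\sigma)|$ copies of the 3-sphere $\partial\sigma$ for each 4-cube $\sigma$ of $Z$. Extend $f$ to $N_0$ by the inclusions, and orient the spheres so that $f_*[N_0]=0$. Boundedly many cubes of $N_0$ lie over each cube of $Z$. Over each 3-cube, equally many are mapped with degree $1$ and with degree $-1$. Arrange them in \emph{pairs} of opposite degree.

\medskip
(1) The three \emph{mid-squares} of a 3-cube are the squares through its center parallel to its faces. They cut the cube into eight \emph{octants}, one at each corner. Choose a vertex $y(\tau)$ of each 3-cube $\tau$ of $Z$, and write $y(x)=y(f(x))$ for a 3-cube $x$ of $N_0$.

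Take a new 3-sphere $S_y$ for each vertex $y$ of $Z$. Let $N$ be the connected sum of these spheres and the components of $N_0$ along the graph $G$ with the following edges.
\begin{itemize}
\item[(a)] For each edge $yy'$ of $Z$, an edge joins $S_y$ to $S_{y'}$.
\item[(b)] For each 3-cube $x$ of $N_0$, an edge joins the component of $x$ to $S_{y(x)}$. Its ball in $x$ is a small cube inside the octant whose corner is mapped to $y(x)$.
\item[(c)] For each pair $\{x,x'\}$ there is an edge whose balls are small cubes concentric with $x$ and $x'$. Their boundaries are glued by $(f|_{x'})^{-1}\circ f|_x$, which reverses orientation.
\end{itemize}

We first choose knots as in Lemma \ref{lem:cancel}. As a spanning tree of $G$, take the (a)-edges coming from the spanning tree of $Z$, and one (b)-edge for each component of $N_0$. We order the other edges and define their knots as follows.

The (a)-edges come first, in the order given by admissibility. The knot of such an edge runs through four spheres $S_y$, following the boundary of its square.

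The (b)-edges come next. Order them so that each corresponding cube $x$ shares a square with a cube $x^*$ whose (b)-edge is in the tree or comes earlier. The knot of $x$ passes from $S_{y(x)}$ into $x$, crosses the common square into $x^*$, and exits to $S_{y(x^*)}$. It returns along (a)-edges, following an edge path of length at most 6 in $f(x)\cup f(x^*)$.

The (c)-edges come last. The knot of $\{x,x'\}$ passes from $S_{y(x)}$ into $x$, then into $x'$ through their (c)-sphere, and back to $S_{y(x')}=S_{y(x)}$.

These knots $K_i$ satisfy the hypothesis of Lemma \ref{lem:cancel}. Each cube of $N_0$ and each sphere $S_y$ is visited boundedly many times.

Let $\Theta\subset N$ be the union of what remains of the mid-squares of all 3-cubes of $N_0$. The mid-squares continue across the faces of the cubes. They also continue across the (c)-spheres, because these were glued by means of $f$. So $\Theta$ is a closed immersed surface. Its triple points in $N_0$ were the centers of the cubes, and these have been removed. Hence its double curves form a link $\Lambda_0$, which is disjoint from $L$.

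Let $\Theta'$ be the union of $\Theta$ and the (a)-spheres. Each component of $N\setminus\Theta'$ lies, for a single vertex $y$ of $Z$, in the union of $S_y$ and the octants whose corners are mapped to $y$. Indeed, $y$ does not change when we cross a face of a cube, a (b)-sphere or a (c)-sphere. The two sides of a sheet of $\Theta'$ belong to different vertices $y$.

Regard each $S_y$ as the boundary of a 4-cube, and the balls removed from it as small cubes. Take the $K_i$ to be polygonal, with boundedly many segments in each cube, transverse to $\Theta'$, and disjoint from each other and from $\Lambda_0\cup L$. Each cube now contains boundedly many flat pieces of these objects. So $N$ has a triangulation, with boundedly many simplices in each cube, in which they are all subcomplexes.

Let $X$ be the exterior of $\Lambda_0\cup L\cup\bigcup_iK_i$, formed in the second barycentric subdivision, and put $F=\Theta'\cap X$. Then $F$ is a properly embedded two-sided surface. Each circle of $\partial F$ either is a meridian or runs along a component of $\Lambda_0$, so it is essential in $\partial X$. By the previous paragraphs, $F$ cuts $X$ into $O(|Z|)$ pieces with boundedly many tetrahedra each. Lemma \ref{lem:pieces} gives $\smc(X)=O(|Z|)$.

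Fill the tori around $\Lambda_0$ along their meridians, and those around the $K_i$ along longitudes. By Lemma \ref{lem:cancel} the result is the exterior of $L$ in $M$. This proves (1).

\medskip
(2) Take $M\times[0,1]$ and $|\gamma(\sigma)|$ copies of each 4-cube $\sigma$. Identify $M\times\{1\}$ and the boundaries of these cubes with $N_0$, and glue the two members of each pair by means of $f$. We get an oriented pseudomanifold $W_0$ with boundary $M\times\{0\}$. Its cubes are embedded, because $f$ is injective on each cube, and boundedly many of them meet at a vertex. It is a manifold except along the vertices and edges that are disjoint from $M\times\{0\}$.

Subdivide $W_0$ barycentrically. For such an edge $e$, the star of its barycenter is the join of $\partial e$ with the cone on a closed oriented surface. Replace this cone by a triangulated handlebody. Now the link of each such vertex of $W_0$ is a closed oriented 3-manifold. By Rokhlin's theorem it bounds an oriented 4-manifold, which we put in place of the star of the vertex.

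At each of the two stages the stars have disjoint interiors, and only finitely many triangulated links occur. For each link, fix one triangulated filling in which it is a full subcomplex. The result is the required 4-manifold.
\end{proof}

\section{Fillings in products of trees}\label{sec:trees}

A simplicial triangulation of a closed 3-manifold is \emph{$D$-regular} if each vertex lies in at most $D$ tetrahedra, and the vertices are colored by $0,1,2,3$ so that each tetrahedron has all four colors. This section proves the following.

\begin{proposition}\label{prop:filling}
For each $D$ there is a constant $C$ with the following property. Suppose that $M$ has a $D$-regular triangulation with $n$ tetrahedra and that $L$ is a link in its $1$-skeleton. Then $(M,L)$ has an $(8D+3)$-filling in a complex $Z$ with $|Z|\leqslant Cn\log^3n$.
\end{proposition}

\subsection{Addresses}

Write $v_i(x)$ for the vertex of color $i$ of a tetrahedron $x$. Put $\epsilon(x)=1$ if the order $v_0(x),\dots,v_3(x)$ gives the orientation of $M$, and $\epsilon(x)=-1$ otherwise. Tetrahedra sharing a triangle have opposite signs. The triangles missing the color $0$ pair off the tetrahedra, so
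\begin{equation}\label{eq:balance}
\sum_x\epsilon(x)=0.
\end{equation}

Let $T$ be the infinite tree with one edge $e_w$ for each finite binary word $w$. The edge $e_\emptyset$ starts at the root, and $e_{w0}$ and $e_{w1}$ start where $e_w$ ends. A 4-cube of $T^4$ has the form $\sigma=e_{w_0}\times\dots\times e_{w_3}$. Its \emph{type} is $k=(k_0,\dots,k_3)$, where $k_i$ is the length of $w_i$. We put $|k|=\sum k_i$, so there are $2^{|k|}$ cubes of type $k$.

Give each vertex $v$ of $M$ an infinite binary word, its \emph{address}. The \emph{box} $B(\sigma)$ is the set of tetrahedra $x$ such that the address of $v_i(x)$ begins with $w_i$ for every $i$. The boxes of a given type partition the tetrahedra. We call $\sigma$ \emph{heavy} if its type is $0$ or $|B(\sigma)|>4D$. Shortening one of the words of a heavy cube gives a heavy cube. Define a 4-chain $c$ by
\[
c(\sigma)=\sum_{x\in B(\sigma)}\epsilon(x)\quad\text{if $\sigma$ is heavy},\qquad c(\sigma)=0\quad\text{otherwise}.
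\]

\begin{lemma}\label{lem:random}
The addresses can be chosen so that
\[
\sum_{\sigma\text{ heavy}}\bigl(1+|c(\sigma)|\bigr)=O(n\log^3n),
\]
where the implied constant depends only on $D$.
\end{lemma}

\begin{proof}
Choose all digits of all addresses independently and uniformly. Fix a type $k$, put $s=|k|$, and let $A_k$ be the contribution of the cubes of type $k$ to the sum. Let $p(x,x')$ be the probability that $x$ and $x'$ lie in the same box of type $k$. It equals $2^{-s}$ if $x$ and $x'$ have no common vertex. A tetrahedron shares a vertex with at most $4D$ tetrahedra, counting itself.

Suppose that $2^s\leqslant n$. By \eqref{eq:balance},
\[
\mathbb{E}\sum_{\sigma\text{ of type }k}\Bigl(\sum_{x\in B(\sigma)}\epsilon(x)\Bigr)^2
=\sum_{x,x'}\epsilon(x)\epsilon(x')\bigl(p(x,x')-2^{-s}\bigr)\leqslant4Dn.
\]
The Cauchy--Schwarz inequality then gives
\[
\mathbb{E}A_k\leqslant2^s+\sqrt{4Dn\,2^s}\leqslant(1+2\sqrt D)\sqrt{n\,2^s}.
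\]

Suppose that $2^s>n$. A heavy cube of type $k$ has $1+|c(\sigma)|\leqslant2|B(\sigma)|$. Each tetrahedron in its box is disjoint from some other tetrahedron in the same box. So $A_k$ is at most twice the number of ordered pairs of disjoint tetrahedra lying in a common box of type $k$, and
\[
\mathbb{E}A_k\leqslant2n^2\,2^{-s}.
\]

There are at most $(s+1)^3$ types with $|k|=s$. Both estimates are $O(n)$ at $s=\log n$ and decay geometrically away from it. Hence $\mathbb{E}\sum_kA_k=O(n\log^3n)$, and some choice of addresses does not exceed the expectation.
\end{proof}

Fix such addresses. The union $Y$ of the heavy cubes is then a finite subcomplex of $T^4$.

\subsection{The cubical map}

\begin{lemma}\label{lem:map}
There are a decomposition of $M$ into cubes, with $L$ in its $1$-skeleton, and a map $f:M\to Y$ sending each cube isometrically onto a cube, such that $f_*[M]=\partial c$ and at most $8D$ $3$-cubes lie over any $3$-cube.
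\end{lemma}

\begin{proof}
Regard the vertices of $M$ as a basis of a real vector space. For each tetrahedron $x$, let $O_x$ be the orthant of the points $\sum t_iv_i(x)$ with all $t_i\geqslant0$. The union $O$ of these orthants is the infinite cone on $M$. Decompose it into unit cubes, and write $(x,k)$ for the cube $\prod[k_i,k_i+1]$ in $O_x$.

The address of $v$ determines a unit-speed ray $\rho_v:[0,\infty)\to T$ from the root. Define $\Phi:O\to T^4$ by
\[
\Phi\Bigl(\sum t_iv_i(x)\Bigr)=\bigl(\rho_{v_0(x)}(t_0),\dots,\rho_{v_3(x)}(t_3)\bigr).
\]
This is well defined because all the rays start at the root. It maps $(x,k)$ isometrically onto the cube of type $k$ whose box contains $x$. Let $U\subset O$ be the union of the 4-cubes with heavy image. Orient $O_x$ by $\epsilon(x)$ times its standard orientation. Then $\Phi_*[U]=c$.

The set $U\cap O_x$ is a non-empty finite union of sets $\prod[0,b_i]$ with all $b_i\geqslant1$. Suppose that $x'$ is the neighbor of $x$ across the face opposite $v_i(x)$. If $k_i=0$, then $(x,k)$ and $(x',k)$ have the same image. So the cubes of $U$ in neighboring orthants match along their common face.

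It follows that every ray from the origin in $O$ meets the frontier $\partial U$ exactly once. Thus radial projection is a homeomorphism from $\partial U$ to $M$. The frontier is the union of the 3-cubes that separate a cube $(x,k)$ of $U$ from a cube of $O_x$ outside $U$. Over an edge of $M$ it is an edge path. We use this decomposition of $M$ and put $f=\Phi|_{\partial U}$. Then $f_*[M]=\partial c$.

A 3-cube $\tau$ in the image of $f$ is a face of one heavy 4-cube and of the two cubes obtained from it by extending one word by a digit. Distinct 3-cubes over $\tau$ lie in distinct orthants $O_x$. Each such $x$ belongs to the box of one of these two cubes, and that cube is not heavy. So there are at most $8D$ of them.
\end{proof}

\subsection{Bounding the coefficients}

The coefficients of $\partial c$ are at most $8D$ in absolute value, but those of $c$ may be large. We distribute their binary digits over a fifth tree.

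\begin{proof}[Proof of Proposition \ref{prop:filling}]
For $j\geqslant0$, let $c_j$ be the chain obtained from $2^{-j}c$ by rounding each coefficient towards zero. The coefficients of $c_j-2c_{j+1}$ lie in $\{0,\pm1\}$. A 3-cube of $T^4$ is a face of at most three 4-cubes. So the coefficients of $\partial c_j$ differ from those of $2^{-j}\partial c$ by at most 3, and have absolute value at most $8D+3$.

Put $Y_0=Y$. For $j\geqslant1$, let $Y_j$ be the union of the cubes $\sigma$ with $|c(\sigma)|\geqslant2^j$. Then $Y_{j+1}\subset Y_j$, and $c_j$ is a chain in $Y_j$.

Let $T'$ be the rooted binary tree whose vertices are the finite binary words $u$. Write $|u|$ for the length of $u$. For $u\neq\emptyset$, let $d_u$ be the edge from the parent of $u$ to $u$. Define
\[
Z=(\{\emptyset\}\times Y)\cup\bigcup_{u\neq\emptyset}(d_u\times Y_{|u|})\subset T'\times T^4.
\]
By Lemma \ref{lem:random},
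\[
|Z|=\sum_{j\geqslant0}2^j|Y_j|\leqslant16\sum_{\sigma\text{ heavy}}\bigl(1+2|c(\sigma)|\bigr)=O(n\log^3n).
\]
Identify $Y$ with $\{\emptyset\}\times Y$, and put
\begin{align*}
\gamma&=c+\partial\sum_{u\neq\emptyset}d_u\times c_{|u|}\\
&=\sum_u\{u\}\times\bigl(c_{|u|}-2c_{|u|+1}\bigr)-\sum_{u\neq\emptyset}d_u\times\partial c_{|u|}.
\end{align*}
The first expression and Lemma \ref{lem:map} give $\partial\gamma=f_*[M]$. The second shows that the coefficients of $\gamma$ are at most $8D+3$ in absolute value.

It remains to check that $Z$ is admissible. List the factor $T'$ first. To \emph{lower} a coordinate is to move it one step towards the root. For a vertex $y$ of $Z$ other than the product of the roots, let $j(y)$ be the first coordinate of $y$ that is not at the root. The edge that lowers this coordinate lies in $Z$. For the factor $T'$ this holds by the definition of $Z$. For the other factors it holds because then $y\in Y$, and shortening words preserves heaviness. These edges form a spanning tree.

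Any other edge $e$ of $Z$ lowers a coordinate $i>j(y)$ of its upper endpoint $y$. Lowering the coordinate $j(y)$ sweeps $e$ across a square, which lies in $Z$ for the same two reasons. The other sides of this square are the tree edges at the two ends of $e$, and an edge parallel to $e$ that is one step closer to the product of the roots. So it suffices to order the edges by their distance from that vertex.
\end{proof}

\section{Stable maps and hyperbolic volume}\label{sec:volume}

To apply Proposition \ref{prop:filling} we need regular triangulations of linear size. For closed manifolds these are obtained in \cite[Section~2.1]{MW23}, following Gromov \cite{Gro96}, by means of convex surfaces in hyperbolic space. We give a combinatorial argument that also keeps track of a link. It uses Kirkpatrick's idea \cite{Kir83} of deleting an independent set of vertices.

\begin{lemma}\label{lem:sphere}
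For each $D$ there is a constant $C$ with the following property. A simplicial triangulation of $S^2$ with $m$ vertices, all of valence at most $D$, extends to a regular cell decomposition of the $3$-ball with at most $Cm$ cells, each incident to at most $C$ others.
\end{lemma}

\begin{proof}
We may assume that $D\geqslant1200$. Put $k=\lfloor D/2\rfloor-5$. For $m\geqslant1000$ we describe a \emph{round}, which produces a triangulation with at most $47m/48$ vertices, again of valence at most $D$.

At least half of the vertices have valence at most 11, so $\lceil m/24\rceil$ of these are pairwise non-adjacent. Delete them one at a time, and triangulate each hole by the diagonals from one of its vertices. The edges outside the hole that join non-consecutive vertices of it do not cross, so some vertex of the hole lies on none of them. Using that vertex keeps the triangulation simplicial. Afterwards all valences are at most $9D$.

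Next, split one at a time the vertices whose valence now exceeds $k$. If such a vertex has valence $d$ when its turn comes, divide its link into $r=\lceil d/k\rceil$ arcs of nearly equal length, and cone each arc to a new vertex. Join consecutive new vertices, and triangulate the resulting $r$-gon by a zigzag. For $r=2$ use a single edge.

Each new vertex has valence at most $k+5$, and each neighbor gains at most one edge. New vertices are never split, so no valence more than doubles during this step. Hence the final valences are at most $2(k+5)\leqslant D$. Fewer than $\sum d/k\leqslant12m/k\leqslant m/48$ vertices have been added, as required.

Each operation replaces a disk of bounded size by another with the same boundary. Realize it by attaching a 3-cell between the two disks. Each vertex takes part in boundedly many operations in one round. Insert a product layer $S^2\times[0,1]$ before each round, so that a vertex is involved in only one round. When fewer than 1000 vertices remain, cap off with a 3-cell. We obtain a ball, and its number of cells is bounded by a geometric series with sum $O(m)$.
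\end{proof}

\begin{lemma}\label{lem:regular}
There is a universal constant $D$ with the following property. Suppose that a closed $3$-manifold $M$ has a triangulation with $n$ tetrahedra and with $L$ in its $1$-skeleton. Then it has a $D$-regular triangulation with at most $Dn$ tetrahedra whose $1$-skeleton contains a link isotopic to $L$.
\end{lemma}

\begin{proof}
After two barycentric subdivisions the triangulation is simplicial. Truncate first the vertices and then the edges of all the tetrahedra. This decomposes $M$ into a ball around each vertex, a prism over a polygon around each edge, and a truncated octahedron in each tetrahedron. Triangulate each polygon by a zigzag, and cut its prism accordingly. The complement of the balls then has $O(n)$ cells, each incident to boundedly many others.

The link $L$ meets each ball and each original prism in at most one unknotted arc. So we can isotope it to run along vertical edges of the prisms and along simple edge paths in the boundary spheres of the balls. Subdivide barycentrically, and decompose each ball by Lemma \ref{lem:sphere}. Finally subdivide barycentrically once more, and color each vertex by the dimension of its cell.
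\end{proof}

\begin{theorem}\label{thm:triangulated}
There is a universal constant $C$ with the following property. Let $M$ be a closed orientable $3$-manifold triangulated with $n\geqslant2$ tetrahedra, and let $L$ be a link in the $1$-skeleton. Then $\smc(M,L)\leqslant Cn\log^3n$. Moreover, $M$ bounds an oriented $4$-manifold triangulated with at most $Cn\log^3n$ simplices, at most $C$ of which meet at any vertex.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:regular}, Proposition \ref{prop:filling} and Proposition \ref{prop:chain} in turn.
\end{proof}

\begin{theorem}\label{thm:volume}
There is a universal constant $C$ with the following property. Let $M$ be a compact orientable $3$-manifold whose boundary is a possibly empty union of tori, let $L\subset M$ be a possibly empty link, and put $V=\vol(E(L))$. Then
\[
\frac{V}{2\voct}\leqslant \smc(M,L)=\bsc(M,L)\leqslant C\,V\log^3(V+2).
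\]
\end{theorem}

\begin{proof}
The equality and the lower bound follow from Theorems \ref{thm:IK} and \ref{thm:CT}.

Let $H$ be a hyperbolic 3-manifold of finite volume. By Theorem \ref{thm:JT}, it is a Dehn filling of a manifold $X$ with a simplicial triangulation by $O(\vol(H))$ tetrahedra. On each boundary torus of $X$ choose an essential simple edge loop, and attach the cone on this loop. Complete this disk to a solid torus by coning off the sphere obtained by cutting along it. The two edges joining the two cone points form the core of the solid torus.

Thus $X$ is the exterior of a link in the 1-skeleton of a closed manifold with $O(\vol(H))$ tetrahedra. Hyperbolic volumes have a positive lower bound, so Theorem \ref{thm:triangulated} gives
\[
\smc(H)\leqslant\smc(X)\leqslant C\,\vol(H)\log^3(\vol(H)+2).
\]

By the geometrization theorem, $E(L)$ is obtained by connected sums and gluings along tori from graph manifolds and from hyperbolic manifolds $H_i$ with $\sum\vol(H_i)=V$. Theorem \ref{thm:IK} yields
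\[
\smc(M,L)\leqslant\sum_i\smc(H_i)\leqslant C\,V\log^3(V+2).\qedhere
\]
\end{proof}

\section{Shadow complexity and branched shadow complexity}\label{sec:branching}

\begin{theorem}\label{thm:branching}
For every $(M,L)$ as in Theorem $\ref{thm:volume}$ we have
\[
\shc(M,L)\leqslant\smc(M,L)\leqslant7\,\shc(M,L).
\]
There is a hyperbolic $3$-manifold $X$ with $\shc(X)=1$ and $\smc(X)\geqslant2$.
\end{theorem}

\begin{proof}
The first inequality follows from $\smc=\bsc$. A shadow of $(M,L)$ becomes a shadow of $E(L)$ after recoloring. So by Theorems \ref{thm:IK} and \ref{thm:CT}, the second inequality follows once we show that $\smc(X_Q)\leqslant7q$ when $Q$ has $q$ vertices.

Draw each block on a disk as a square with its two diagonals, which cross once. Join the disks by $2q$ bands to form an oriented surface. An orientation-preserving homeomorphism of a sphere with three marked points is determined up to isotopy by the permutation of these points. So each gluing of blocks is realized by a 3-braid with at most three crossings in the corresponding band. The diagram has at most $q+6q$ crossings, and Lemma \ref{lem:diagram} applies.

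\medskip
For the example, consider polyhedra $Q$ with one vertex. The singular set consists of two loops $a$ and $b$, and the $r$ circles of $\partial Q$ spell cyclic words in $a$ and $b$. The link of the vertex is the complete graph on the four ends of the loops. Thus each pair of distinct ends is joined by exactly one passage of the words through the vertex. Let $A_Q$ be the $2\times r$ matrix of exponent sums, with rows indexed by $a$ and $b$. The exact sequence of the pair $(\#_2S^1\times S^2,X_Q)$ gives
\[
H_1(X_Q)\cong\Z^2\oplus\bigl(\Z^r/\text{the rows of }A_Q\bigr).
\]

The two words $a^2bab^{-1}$ and $b$ join each pair of ends once, so they define such a polyhedron $Q$. Put $X=X_Q$. Then $X$ is hyperbolic of volume $2\voct$, it has two cusps, and $\shc(X)=1$. The rows of $A_Q$ are $(3,0)$ and $(0,1)$, so $H_1(X)\cong\Z^2\oplus\Z/3$.

Suppose that $\bsc(X)=1$. By Theorem \ref{thm:CT}, the interior of $X$ contains a manifold $X'=X_{Q'}$, where $Q'$ is branched with one vertex, whose complementary pieces are graph manifolds. We claim that $X\cong X'$.

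Since $X$ is irreducible and atoroidal, each torus of $\partial X'$ cuts off a submanifold $R\subset X$ of one of three kinds: a boundary collar, a solid torus, or a knot exterior contained in a ball. In the last case we can replace $R$ by a solid torus without changing the homeomorphism type of $X$. If $R$ contained $X'$, then $X$ would be a Dehn filling of a graph manifold, which is impossible. Treating the tori in turn, we see that $X$ is a Dehn filling of $X'$. The two manifolds have the same volume, while filling a cusp strictly decreases volume \cite[Theorem~6.5.6]{Thu80}. This proves the claim.

Hence $Q'$ has two boundary circles, and $\det A_{Q'}=\pm3$. Orient the circles by the branching, and orient each of $a$ and $b$ so that two of its three passages are positive. Each row of $A_{Q'}$ is then one of
\[
(1,0),\qquad(0,1),\qquad(2,-1),\qquad(-1,2).
\]
Only the last two together have determinant $\pm3$, and they force the words to be $a^2b^{-1}$ and $b^2a^{-1}$. Both of these words join the terminal end of $a$ to the terminal end of $b$, which is a contradiction. Therefore $\smc(X)=\bsc(X)\geqslant2$.
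\end{proof}

\end{document}
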